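# Blow-up up to the Strauss exponent for Schrödinger equations without gauge invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\frac12\Delta u=F(u)$ on $\mathbb R^d$, with $F$ modelled on $|u|^p$. Miyazaki and Sobajima proved that, below the Strauss exponent, localized solutions have no nonzero scattering state. We weaken their decay hypothesis and prove that every sufficiently small multiple of a nonzero localized datum blows up in finite time. For $F=\lambda|u|^p$ and $d\le9$, both results extend to the Strauss exponent itself. For $p>1+2/d$ we prove matching upper and lower bounds for the lifespan. In a range of exponents that includes the three-dimensional equation with nonlinearity $|u|^2$, every nonzero localized datum blows up, whatever its size.

## 1. Introduction

Consider
$$i\partial_tu+\tfrac12\Delta u=F(u),\qquad u(0)=u_0\in L^2(\mathbb R^d).\tag{1.1}$$
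Throughout, we assume
$$1<p\le p_{\rm st}=\frac{d+2+\sqrt{d^2+12d+4}}{2d}$$
and the following two conditions.

- **(A1)** $F(0)=0$ and $|F(z)-F(w)|\le C(|z|+|w|)^{p-1}|z-w|$.
- **(A2)** $\operatorname{Re}(e^{i\theta_0}F(z))\ge c_0|z|^p$ for some $c_0>0$ and $\theta_0\in\mathbb R$.

Some results also use:

- **(A3)** $e^{i\theta_0}F$ is real-valued.

The model $F(z)=\lambda|z|^p$, $\lambda\in\mathbb C\setminus\{0\}$, satisfies all three. After rotating $u$, we take $\theta_0=0$.

Let $T(u_0)$ be the forward lifespan of the maximal $L^2$ solution. Write $U(t)=e^{it\Delta/2}$ and $\mathcal FH^\beta=\{f:\langle x\rangle^\beta f\in L^2\}$. Set
$$a=\frac2{p-1},\quad b=d-a,\quad s=a-\frac d2,\quad \alpha=\frac{d(p-1)}2-1,\quad \sigma=\frac d2-\alpha,$$
and $\gamma=2+(d+2)p-dp^2$. Then $s>0$, $\sigma>0$, $\alpha<1$, and
$$\sigma-b=s-\alpha=\frac{\gamma}{2(p-1)}\ge0,\tag{1.2}$$
with equality exactly when $p=p_{\rm st}$. Both $b$ and $\alpha$ have the sign of $p-1-2/d$.

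### Previous results

Above $p_{\rm st}$, small localized data scatter [18, 14].

For $p<p_{\rm st}$ and $u_0\in\mathcal FH^s$, Miyazaki and Sobajima [17] proved that a global solution has no nonzero scattering state. For $p\le2$, scattering is meant in $L^2$. For $p>2$, they require a weighted scattering state and a rate of convergence in a Strichartz norm. Grira, Miyazaki and Tayachi [7] recently extended this to inhomogeneous equations. Neither paper treats $p=p_{\rm st}$ or decides whether these solutions are global.

Finite-time blow-up of small solutions was known in two situations:

- For $p\le1+2/d$, under a sign condition on the data (Ikeda–Wakasugi [13]; see also [4, 11]).
- For $p<1+4/d$, for signed data bounded below by $|x|^{-k}$ at infinity, with $k<a$ (Ikeda–Inui [10]).

When $p>1+2/d$, neither covers rapidly decaying data. For $d=3$ and $F=|u|^2$, where $p=p_{\rm st}$, Ginibre and Hayashi [6] proved almost global existence. Global existence for small, smooth, localized data is listed as open in [19] and, in October 2026, in [20].

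### New results

We measure decay by
$$D_f(R)=\sup_{y\in\mathbb R^d}\int_{B(y,R)}|f|\,dx .$$
The first two theorems hold under the following condition.

**(S)** Either $p<p_{\rm st}$; or $p=p_{\rm st}$, $d\le9$ and (A3) holds.

**Theorem 1 (no scattering).** Assume (S). Let $u_0\in L^2$ satisfy
$$D_{u_0}(R)=o(R^\sigma)\qquad(R\to\infty).\tag{1.3}$$
If $T(u_0)=\infty$, then $U(-t)u(t)\to0$ in $\mathcal S'$ as $t\to\infty$.

By Cauchy–Schwarz and density, $D_f(R)=o(R^{d/2-\beta})$ for $f\in\mathcal FH^\beta$ and $0\le\beta<d/2$. Hence (1.3) holds for *all* $u_0\in L^2$ if $p\le1+2/d$, and for $u_0\in\mathcal FH^\alpha$ otherwise. It also holds on $L^1\cap L^2$. So Theorem 1 lowers the weight in [17], reaches the endpoint, and excludes even weak scattering.

**Theorem 2 (small data).** Assume (S). Let $0\ne f\in L^2$ and $T_\varepsilon=T(\varepsilon f)$.

(a) Suppose $D_f(R)=o(R^\sigma)$ and $D_f(R)=O(R^{d/2-\eta})$ for some $\eta>0$. Then $T_\varepsilon<\infty$ for all small $\varepsilon>0$.

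(b) Suppose $f\in L^1\cap L^2$ and $p>1+2/d$. There are $c,C>0$ such that, for all small $\varepsilon>0$,
$$c\,\varepsilon^{-4p(p-1)/\gamma}\le T_\varepsilon\le C\varepsilon^{-4p(p-1)/\gamma}\qquad\text{if }p<p_{\rm st},$$
$$\exp\big(c\,\varepsilon^{-p(p-1)}\big)\le T_\varepsilon\le\exp\big(C\varepsilon^{-p(p-1)}\big)\qquad\text{if }p=p_{\rm st}.$$

**Theorem 3 (all data).** Assume (A3), $1+\frac2{d+2}<p\le p_{\rm st}$, and $(d-2)p\le d$. The last condition is automatic for $d\le5$. If $0\neq u_0\in L^2$ and $\langle x\rangle^2u_0\in L^1$, then $T(u_0)<\infty$. If moreover $1+2/d\le p\le2$, it suffices that $0\ne u_0\in L^1\cap L^2$.

In particular, **every nonzero solution of $i\partial_tu+\frac12\Delta u=|u|^2$ on $\mathbb R^3$ with data in $L^1\cap L^2$ blows up in finite time**, and $\log T_\varepsilon\asymp\varepsilon^{-2}$.

The decay condition (1.3) is optimal at and near $p_{\rm st}$.

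**Proposition 4.** Let $F=|u|^p$ and $2\alpha>s$, which holds for $p$ equal or close to $p_{\rm st}$. There is a global solution that scatters in $L^2$ to a nonzero state, with $D_{u_0}(R)=O(R^\sigma)$ and $u_0\in\mathcal FH^\beta$ for every $\beta<\alpha$.

We do not settle the endpoint $p=p_{\rm st}$ when $d\ge10$ or when (A3) fails.

### Method

Lemma 5 is the test-function estimate of [16, 13]. The idea of comparing it with the size of a free wave comes from [17]. We add two ingredients.

First, the same estimate controls the Duhamel term tested against a free wave. Thus the radiation of a small solution persists, and scattering need not be assumed.

Second, we construct a decaying solution of the free Schrödinger equation with positive real part. It plays the role of the positive self-similar test functions used for critical wave equations [22, 12].

## 2. Preliminaries

Put $\delta_r=d/2-d/r$, $\delta=\delta_{p+1}$ and $q=2/\delta$. The pair $(q,p+1)$ is admissible, and $q>p+1$. We use the dispersive estimate $\|U(t)\|_{L^{r'}\to L^r}\lesssim|t|^{-\delta_r}$ for $r\ge2$, and the Strichartz estimates [2]. Hölder's inequality gives
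$$\big\||v|^{p-1}w\big\|_{L^{q'}(J;L^{(p+1)/p})}\le|J|^{(p-1)s/2}\|v\|^{p-1}_{L^q(J;L^{p+1})}\|w\|_{L^q(J;L^{p+1})}.\tag{2.1}$$

This yields the standard local theory [21, 2]. Solutions are unique in $C_tL^2\cap L^q_{\rm loc}L^{p+1}$, and $\|u(t)\|_2\to\infty$ at a finite maximal time. There is $c_*>0$ with the following property. If $t_0\in J$, $m=\|u(t_0)\|_2$ and $|J|^{s/2}m\le c_*$, then $u$ exists on $J$, its Strichartz norms there are $O(m)$, and
$$\sup_{t\in J}\|u(t)-U(t-t_0)u(t_0)\|_2\le C(|J|^{s/2}m)^{p-1}m\le m/2.\tag{2.2}$$

Define
$$I(R)=\int_0^{R^2}\!\!\int|u|^p\langle x/R\rangle^{-d-1}\,dx\,dt .$$

**Lemma 5.** If $2R^2<T(u_0)$, then $I(R)\lesssim R^b+D_{u_0}(R)$, with a constant independent of $u$.

*Proof.* Choose $\chi\in C_c^\infty(\{t<2,\ |x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]\times B(0,1)$. For an integer $n\ge2p'$, let $\psi=\chi(t/R^2,(x-y)/R)^n$. Then $|\partial_t\psi|+|\Delta\psi|\lesssim R^{-2}\psi^{1/p}$. Testing (1.1) over $t>0$ gives
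$$\iint F(u)\psi=-i\int u_0\psi(0)+\iint u\,(-i\partial_t\psi+\tfrac12\Delta\psi).$$
Take real parts and use (A2) and Hölder's inequality:
$$\iint|u|^p\psi\lesssim D_{u_0}(R)+R^{-2+(d+2)/p'}\Big(\iint|u|^p\psi\Big)^{1/p}.$$
Since $d+2-2p'=b$, Young's inequality gives $\iint|u|^p\psi\lesssim D_{u_0}(R)+R^b$, uniformly in $y$. Now sum, with weights $\langle y/R\rangle^{-d-1}$, over a lattice of spacing $R/\sqrt d$. ∎

For $\phi\in\mathcal S$, let $z_\phi(t)=\langle u(t),U(t)\phi\rangle$, where $\langle f,g\rangle=\int f\bar g$. Duhamel's formula gives $z_\phi'=-i\langle F(u),U(t)\phi\rangle$.

**Lemma 6.** If $R\ge1$ and $2R^2<T(u_0)$, then
$$\int_{R/2}^R|z_\phi'|\,dt\lesssim_\phi R^{-d/2}I(R),\qquad \min_{[R/2,R]}|z_\phi|^p\lesssim_\phi R^{-\sigma}I(R).\tag{2.3}$$

*Proof.* The functions $e^{i|x|^2/2t}\phi$, $t\ge1/2$, are bounded in $\mathcal S$. The explicit formula for $U(t)$ therefore gives
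$$|U(t)\phi(x)|\lesssim R^{-d/2}\langle x/R\rangle^{-d-1}\qquad(R/2\le t\le R).\tag{2.4}$$
This proves the first estimate. By Hölder's inequality it also gives
$$|z_\phi(t)|^p\lesssim R^{-dp/2+d(p-1)}\int|u(t)|^p\langle x/R\rangle^{-d-1}dx .$$
Average over $[R/2,R]$ and use $\sigma=d+1-dp/2$. ∎

## 3. Below the Strauss exponent

**Proof of Theorem 1 for $p<p_{\rm st}$.** Here $b<\min(\sigma,d/2)$. Also $D_{u_0}(R)=o(R^{d/2})$, because $u_0\in L^2$. So Lemma 5 and (1.3) give $I(R)=o(R^{\min(\sigma,d/2)})$. By (2.3),
$$|z_\phi(R)|\lesssim(R^{-\sigma}I(R))^{1/p}+R^{-d/2}I(R)\to0 .\qquad∎$$

This also contains the case $p>2$ of [17]. The hypothesis there is
$$\|u-U(\cdot)u_+\|_{L^{2/\delta_p}(R,\infty;L^p)}=o(R^{-\delta_p/2}).$$
By (2.4), $\|U(t)\phi\|_{p'}\lesssim t^{\delta_p}$. So the mean of $z_\phi$ over $[R/2,R]$ tends to $\langle u_+,\phi\rangle$, which forces $u_+=0$.

The next lemma holds for all $p\le p_{\rm st}$.

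**Lemma 7 (persistence of radiation).** Let $f\in L^2$ with $D_f(R)=O(R^{d/2-\eta})$ for some $\eta>0$. Let $u_0=\varepsilon f$ and $\phi\in\mathcal S$. Then, as $\varepsilon\to0$,
$$\sup\big\{|z_\phi(t)-\varepsilon\langle f,\phi\rangle|:\ t\ge0,\ 2t^2<T_\varepsilon\big\}=o(\varepsilon).$$

*Proof.* Put $\tau=\varepsilon^{-3/(2s)}$, so that $\tau^{s/2}\varepsilon=\varepsilon^{1/4}$. For $t\le\tau$, (2.2) bounds the difference by $C\varepsilon^{1+(p-1)/4}$.

For $t>\tau$, cover $[\tau,t]$ by the intervals $[R/2,R]$ with $R=2^{-j}t\ge\tau$, $j\geq0$. Since $b-d/2=-s$, Lemmas 5 and 6 give
$$|z_\phi(t)-z_\phi(\tau)|\lesssim\sum_R(R^{-s}+\varepsilon R^{-\eta})\lesssim\varepsilon^{3/2}+\varepsilon\tau^{-\eta}.\qquad∎$$

**Theorem 1 implies Theorem 2(a).** Choose $\phi$ with $\langle f,\phi\rangle=1$. For small $\varepsilon$, Lemma 7 gives $|z_\phi(t)|\ge\varepsilon/2$ whenever $2t^2<T_\varepsilon$. If $T_\varepsilon=\infty$, this contradicts Theorem 1. ∎

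**The upper bound in Theorem 2(b) for $p<p_{\rm st}$.** Use the same $\phi$. Since $b>0$ and $f\in L^1$, Lemmas 5 and 6 give
$$\varepsilon^p\lesssim R^{-\sigma}I(R)\lesssim R^{b-\sigma}\qquad(R\ge1,\ 2R^2<T_\varepsilon).$$
By (1.2), $T_\varepsilon\lesssim\varepsilon^{-2p/(\sigma-b)}=\varepsilon^{-4p(p-1)/\gamma}$. ∎

## 4. A free solution with positive real part

For $\operatorname{Re}\zeta>0$, let $G(\zeta,x)=\zeta^{-d/2}e^{-|x|^2/(2\zeta)}$. Then $U(t)G(\zeta)=G(\zeta+it)$. Define
$$\mu=\begin{cases}d/5,&d\le3,\\ (d+2)/6,&4\le d\le8,\\ 19/10,&d=9,\\ 3/2,&d\ge10,\end{cases}\qquad \nu=\frac d2-\mu .$$

The exponent $b$ increases with $p$. At $p_{\rm st}$ it equals $(3d+2-\sqrt{d^2+12d+4})/4$. For $d=1,\dots,9$, this is at most
$$0.22,\quad 0.59,\quad 1,\quad 1.44,\quad 1.90,\quad 2.36,\quad 2.83,\quad 3.30,\quad 3.78,$$
respectively. Hence
$$2\mu>b\qquad\text{if }d\le9\text{ or }b\le2.\tag{4.1}$$

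Put
$$M(w)=\int_0^1y^{\mu-1}(1-y)^{\nu-1}e^{-wy}\,dy .$$

**Lemma 8.** Let $\omega=\pi/4$ if $d\le3$, and $\omega=\pi/2$ if $d\ge4$. Then $\operatorname{Re}\big(e^{-i\omega}M(-i\xi)\big)\ge0$ for all $\xi>0$.

*Proof.* **The case $d\le3$.** Write $M(-i\xi)=P/\mu+Q/\nu$, where
$$P=\mu\int_0^1y^{\mu-1}(1-y)^{\nu}e^{i\xi y}dy,\qquad Q=\nu\int_0^1y^{\mu}(1-y)^{\nu-1}e^{i\xi y}dy .$$
Integration by parts gives $Q-P=i\xi\int_0^1y^\mu(1-y)^\nu e^{i\xi y}dy$. Hence
$$\xi P'=\mu(Q-P),\qquad \xi Q'=i\xi Q+\nu(P-Q).$$
It follows that
$$\big(\xi^{\mu+\nu}(|P|^2-|Q|^2)\big)'=(\nu-\mu)\xi^{\mu+\nu-1}|P-Q|^2\ge0,$$
and so $|Q|\le|P|$.

We claim that $P$ lies in the closed first quadrant. Its weight is $y^{-2/5}$ times a nonnegative nonincreasing function. By the layer-cake formula, it suffices to prove the claim for $\int_0^Ly^{-2/5}e^{iy}dy$, $L>0$.

The sine integral is nonnegative because the weight decreases. For the same reason, the smallest local minimum of the cosine integral on $(0,\infty)$ occurs at $L=3\pi/2$. Use $\cos y\ge1-y^2/2$ on $[0,\sqrt2]$, and bound the weight by its maximum on each of $[\pi/2,\pi]$ and $[\pi,3\pi/2]$. That minimum is then at least
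$$2^{3/10}\big(\tfrac53-\tfrac5{13}\big)-(\pi/2)^{-2/5}-\pi^{-2/5}>1.57-0.84-0.64>0 .$$
This proves the claim. Since $\mu/\nu=2/3$,
$$\mu\operatorname{Re}\big(e^{-i\pi/4}M(-i\xi)\big)\ge\big(2^{-1/2}-\tfrac23\big)|P|\ge0 .$$

**The cases $4\le d\le8$ and $d\ge10$.** Gasper's inequality [5], for the Bessel function of order $1/2$, states that
$$\int_0^\xi(\xi-y)^{2\kappa}y^\kappa\sin y\,dy\ge0\qquad(\xi>0,\ 0\le\kappa\le1).$$
By fractional integration in $\xi$, the exponent $2\kappa$ may be replaced by any larger one. Apply this with $\kappa=\mu-1$, noting that $\nu-1\ge2\kappa$.

**The case $d=9$.** The claim is clear for $\xi\le\pi$. For $\xi>\pi$, deform $[0,1]$ into the upward vertical rays from $0$ and $1$. Bounding the second integral in modulus gives
$$\operatorname{Im}M(-i\xi)\ge\int_0^\infty g(y)\,k(\arctan y)\,e^{-\xi y}dy,$$
where
$$g(y)=y^{0.9}(1+y^2)^{0.8},\qquad k(\varphi)=\sin\big(\tfrac\pi{20}+1.6\varphi\big)-(\sin\varphi)^{0.7}.$$
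We bound $k(\arctan y)$ in three ranges.

- For $y\le1$, use $\varphi^{0.7}\le\varphi+0.14$. Then $k$ is at least the concave function $\sin(\frac\pi{20}+1.6\varphi)-\varphi-0.14$. This is positive at $0$ and $\pi/4$, and exceeds $0.11$ at $\pi/16$ and $3\pi/16$. So $k\ge0$, and $k\ge0.11$ for $\frac15\le y\le\frac23$.
- For $1\le y\le2$, the first term of $k$ exceeds $0.93$, and $(\sin\varphi)^{0.7}\le(2/\sqrt5)^{0.7}<0.93$. So $k\ge0$.
- For $y\ge2$, we have $k\ge\sin(0.85\pi)-1\ge-0.55$.

Also $g(y)\ge y$ on $[0,1]$, and $g(y)\le7e^{1.25(y-2)}$ for $y\ge2$. Therefore
$$e^{2(\xi-\pi)}\operatorname{Im}M(-i\xi)\ge0.11\int_{1/5}^{2/3}ye^{-\pi y}dy-\frac{3.85\,e^{-2\pi}}{\pi-1.25}>0.005-0.004>0 .\qquad∎$$

Now define
$$\Phi(\zeta,x)=\int_0^\infty G(\zeta+h,x)\,h^{\nu-1}dh=\zeta^{-\mu}M\Big(\frac{|x|^2}{2\zeta}\Big).\tag{4.2}$$
For real $\zeta$, the second equality follows from the substitution $h=\zeta(1-y)/y$. It extends to $\operatorname{Re}\zeta>0$ by analyticity.

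**Lemma 9.** Let $\theta=\pi\mu/2-\omega$. For $R>0$, $t\ge0$ and $x\in\mathbb R^d$,
$$\operatorname{Re}\big(e^{i\theta}\Phi(R^2+it,x)\big)\gtrsim R^{-2\mu}\langle x/R\rangle^{-2\mu}\,\mathbf 1_{\{t\le R^2\}} .$$
In particular, the left side is nonnegative for all $t\ge0$.

*Proof.* By scaling, take $R=1$. Note that $|\theta|<\pi/2$.

The function $h(w)=\operatorname{Re}(e^{i\theta}w^\mu M(w))$ is harmonic in the quadrant $-\pi/2<\arg w<0$ and continuous on its closure. It is positive on the positive real axis. By Lemma 8, it is nonnegative on the negative imaginary axis. Moreover $|h(w)|\lesssim|w|^\mu$ with $\mu<2$. By the Phragmén–Lindelöf principle and the strong maximum principle, $h>0$ in the quadrant.

For $x\ne0$, it follows that
$$\operatorname{Re}\big(e^{i\theta}\Phi(1+it,x)\big)=(|x|^2/2)^{-\mu}\,h\Big(\frac{|x|^2}{2(1+it)}\Big)>0 .$$
Positivity also holds at $x=0$, where the argument of $e^{i\theta}\Phi$ lies in $(-\omega,\theta]$.

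By Watson's lemma, $h(w)\to\Gamma(\mu)\cos\theta>0$ as $w\to\infty$ with $|\arg w|\le\pi/4$. This gives the lower bound for $t\le1$ and large $|x|$. Compactness gives it for $t\le 1$ and bounded $x$. ∎

## 5. The Strauss exponent

### 5.1 Estimates at all scales

In this subsection, assume (A3) and $0<b<2\mu$. Let $\Lambda>1$ satisfy either $2\Lambda^2<T(u_0)$ or $\Lambda=T(u_0)=\infty$. Suppose that
$$I(R)\le C_0R^b\qquad\text{for all finite }R\in[1,\Lambda].\tag{5.1}$$
Constants may depend on $C_0$, but not on $\Lambda$.

Put $\Omega=(0,\Lambda^2)\times B(0,\Lambda)$ and
$$Z_r(t)=r^a\langle u(t),G(r^2+it)\rangle,\qquad \mathcal B(r)=r^a\iint_\Omega F(u)\,\overline{G(r^2+it,x)}\,dx\,dt,$$
$$Y(R)=R^{-b}\int_0^{R^2}\!\!\int|u|^pe^{-|x|^2/(4R^2)}dx\,dt .$$
Clearly,
$$Y(R)\lesssim1\quad(1\le R\le\Lambda),\qquad |Z_r(0)|\lesssim r^{-b}D_{u_0}(r).\tag{5.2}$$
Let $K(\lambda)=\lambda^{1-a}(\lambda^2-1)^{\nu-1}$. This function is $O(\lambda^{b-2\mu-1})$ at infinity and is integrable on $(1,\infty)$.

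**Lemma 10.** For $1\le r\le R\le\Lambda$ with $R$ finite, the following hold.

(i) $\sup_{r'\ge1}|\mathcal B(r')|\lesssim1$.

(ii) $|Z_r(t)-Z_r(0)+i\mathcal B(r)|\lesssim(r/R)^s$ for $rR/2\le t\le rR$.

(iii) $\displaystyle Y(R)\lesssim\int_1^\infty K(\lambda)|\mathcal B(\lambda R)|\,d\lambda+R/\Lambda$.

(iv) If $p=p_{\rm st}$ and $A(r,R)=\min_{[rR/2,rR]}|Z_r|$, then
$$A(1,R)^p+\int_1^RA(r,R)^p\,\frac{dr}r\lesssim Y(R).$$

*Proof.* For any $r\ge1$, put $\ell=(r^2+t^2/r^2)^{1/2}$ and $\rho=\max(\ell,|x|)$. Then $\ell\ge\max(r,\sqrt t,t/r)$, and
$$|G(r^2+it,x)|=(r\ell)^{-d/2}e^{-|x|^2/(2\ell^2)}\lesssim(r\rho)^{-d/2}.\tag{5.3}$$
By (5.1) at the scale $\min(\lambda,\Lambda)$, we have $\iint_{\Omega\cap\{\rho\le\lambda\}}|u|^p\lesssim\lambda^b$ for all $\lambda\ge1$. Dyadic summation gives
$$r^a\iint_{\Omega\cap\{\rho\ge\lambda\}}|F(u)|\,|G(r^2+it,x)|\lesssim(r/\lambda)^s\qquad(\lambda\ge r).\tag{5.4}$$
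Taking $\lambda=r$ proves (i).

For (ii), Duhamel's formula gives $Z_r(t)-Z_r(0)=-ir^a\int_0^t\!\int F(u)\overline G$. We compare this domain of integration with $\Omega$. The part of $\Omega$ after time $t$ lies in $\{\rho\ge\max(r,R/2)\}$, so (5.4) controls it. The part of $(0,t)\times\mathbb R^d$ outside $\Omega$ is empty if $\Lambda=\infty$. Otherwise, on that part $|x|\ge\Lambda$ and $\ell\le\sqrt2\Lambda$, so
$$|G|\lesssim(r\Lambda)^{-d/2}\langle x/\Lambda\rangle^{-d-1}.$$
It therefore contributes at most $Cr^a(r\Lambda)^{-d/2}I(\Lambda)\lesssim(r/\Lambda)^s$.

For (iii), the region $|x|\ge\Lambda$ contributes $O(R/\Lambda)$ to $Y(R)$, by (5.1). Since $F(u)\ge c_0|u|^p$ is real, Lemma 9 bounds the remaining part by a constant times
$$R^{2\mu-b}\Big|\iint_\Omega F(u)\,\overline{\Phi(R^2+it,x)}\Big|=2\Big|\int_1^\infty K(\lambda)\mathcal B(\lambda R)\,d\lambda\Big| .$$
Here we put $h=R^2(\lambda^2-1)$ in (4.2). Fubini's theorem applies by (5.4).

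For (iv), note that $R/2\le\ell\le\sqrt2R$ when $rR/2\le t\le rR$. Use (5.3) and Hölder's inequality, and average in time:
$$A(r,R)^p\lesssim r^{\sigma-b}R^{-\sigma}\int_{rR/2}^{rR}\!\int|u|^pe^{-|x|^2/(4R^2)}dx\,dt .$$
At $p_{\rm st}$ we have $\sigma=b$. Taking $r=1$ bounds the first term in (iv). Integrating against $dr/r$ bounds the second, since a given $t$ occurs only for $t/R\le r\le2t/R$. ∎

### 5.2 Proof of Theorem 1 for $p=p_{\rm st}$

By Lemma 5, (1.3) and (4.1), Section 5.1 applies with $\Lambda=\infty$. By (2.3), $\int_{R/2}^R|z_\phi'|\lesssim R^{-s}$. Hence $U(-t)u(t)$ converges in $\mathcal S'$ to some $u_+$. Put
$$A(r)=\lim_{t\to\infty}Z_r(t)=r^a\langle u_+,G(r^2)\rangle .$$
By Lemma 10(iv), (5.2) and Fatou's lemma,
$$A\in L^p\big((1,\infty),dr/r\big),\qquad|A(1)|^p\lesssim\liminf_{R\to\infty}Y(R).$$

By (ii), $A(r)=Z_r(0)-i\mathcal B(r)$. So (iii) gives
$$Y(R)\lesssim\int_1^\infty K(\lambda)|A(\lambda R)|\,d\lambda+\sup_{r\ge R}|Z_r(0)| .$$
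The first term belongs to $L^p((1,\infty),dR/R)$, by Minkowski's inequality. The second tends to zero, by (5.2) and (1.3). Thus $\liminf Y=0$, and so $A(1)=0$.

The hypotheses are translation invariant. Hence $u_+*e^{-|x|^2/2}\equiv0$, and therefore $u_+=0$. ∎

This also completes the proof of Theorem 2(a).

### 5.3 The upper bound in Theorem 2(b) for $p=p_{\rm st}$

After a translation, we may assume $\langle f,G(1)\rangle\ne0$. Let $\Lambda>1$ satisfy $2\Lambda^2<T_\varepsilon$. By Lemma 5, (5.1) holds uniformly for $\varepsilon\le1$. Lemmas 7 and 10(iv) give
$$Y(R)\ge m_0:=c\,\varepsilon^p\qquad(1\le R\le\Lambda).$$
Let $H=\varepsilon^{-N}$, with $N$ fixed so large that $H^{-1}$, $H^{-s}$, $H^{-b}$ and $H^{b-2\mu}$ are all at most $\varepsilon^{p+1}$.

**Claim.** There is $c_1>0$ such that the following holds for small $\varepsilon$. Let $m\ge m_0$, $L\ge1$, $R_0\ge H$ and $R_1=e^LR_0$, with $H^2R_1\le\Lambda$. If $Y\ge m$ on $[R_0,\Lambda]$, then $Y\ge c_1m^pL$ on $[H^2R_1,\Lambda]$.

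To prove it, let $R\in[R_0,R_1]$. By Lemma 10(i) and (iii),
$$m\lesssim\int_1^HK(\lambda)|\mathcal B(\lambda R)|\,d\lambda+\varepsilon^{p+1}.$$
The last term is absorbed on the left. Minkowski's inequality then gives
$$mL^{1/p}\lesssim\|\mathcal B\|_{L^p([R_0,HR_1],\,dr/r)} .$$
Now let $R\in[H^2R_1,\Lambda]$. By (ii) and (5.2), $|\mathcal B(r)|\lesssim A(r,R)+r^{-b}+(r/R)^s$ for $1\le r\le R$. So (iv) gives
$$\|\mathcal B\|_{L^p([R_0,HR_1],\,dr/r)}\lesssim Y(R)^{1/p}+\varepsilon^{p+1}.$$
Absorbing the error again proves the claim.

Apply the claim repeatedly, starting from $R_0=H$, with
$$m_j=2^jm_0,\qquad L_j=1+2c_1^{-1}m_j^{1-p}.$$
Each application doubles the lower bound. We obtain $Y(\Lambda)\ge2^nm_0$ provided that
$$\log\Lambda\ge\log H+\sum_{j<n}(L_j+2\log H).$$
Since $Y\lesssim1$, this condition must fail for some $n=O(\log(1/\varepsilon))$. Therefore
$$\log\Lambda\lesssim m_0^{1-p}+\log^2(1/\varepsilon)\lesssim\varepsilon^{-p(p-1)}.\qquad∎$$

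## 6. Proof of Theorem 3

The hypotheses on $p$ give $-2<b\le2$. If $p=p_{\rm st}$, they force $d\le5$, so (S) holds in all cases. Suppose that $u$ is global. Then Theorem 1 applies, and we show that $u_0=0$.

**Step 1: $u\in L^p((0,\infty)\times\mathbb R^d)$.** If $b\le0$, this follows from Lemma 5.

If $b>0$, apply Section 5.1 with $\Lambda=\infty$. By Theorem 1 and Lemma 10(ii),
$$|\mathcal B(r)|=|Z_r(0)|\le r^{-b}\|u_0\|_1 .$$
Lemma 10(iii) gives $R^bY(R)\lesssim\|u_0\|_1$. Let $R\to\infty$.

In particular, $E(t):=\int_t^\infty\!\int|u|^p\to0$ as $t\to\infty$.

**Step 2: tails.** Suppose $\langle x\rangle^2u_0\in L^1$. This step is used only when $b<0$ or $p>2$.

Let $g_r=r^dG(r^2+it,x)$. By (5.3), $|g_r|\le1$ everywhere. Also $|g_r|\le1-c$ where $\max(\sqrt t,|x|)\ge r$, with $c>0$ depending only on $d$. Finally, $g_r\to1$ pointwise as $r\to\infty$.

Theorem 1 and Duhamel's formula give $\iint F(u)\bar g_r=-i\int u_0e^{-|x|^2/(2r^2)}$. Subtract this identity from its limit as $r\to\infty$. Since $F\ge0$, we obtain
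$$\iint_{\max(\sqrt t,|x|)\ge r}|u|^p\lesssim\int|u_0|\big(1-e^{-|x|^2/(2r^2)}\big)\lesssim r^{-2}.\tag{6.1}$$

**Step 3: the case where $b\le0$ or $\liminf_{t\to\infty}\|u(t)\|_2<\infty$.** Let $q_*=2+4/d$ and $\vartheta=1/(q_*-p)\in(0,1)$. Then $p\vartheta-1$ has the sign of $b$. For $J=[t,t']$, Hölder's and Strichartz's inequalities give, with norms on $J\times\mathbb R^d$,
$$\|F(u)\|_{L^{q_*'}}\lesssim E(t)^{1-\vartheta}\|u\|_{L^{q_*}}^{p\vartheta},\qquad \|u\|_{L^{q_*}}\lesssim\|u(t)\|_2+E(t)^{1-\vartheta}\|u\|_{L^{q_*}}^{p\vartheta}.$$

It follows that $\mathcal N(t)=\|u\|_{L^{q_*}((t,\infty)\times\mathbb R^d)}$ is finite. For $b\le0$, absorb the last term when $t$ is large. For $b>0$, use a continuity argument in $t'$, starting from a large $t$ in a sequence along which $\|u(t)\|_2$ is bounded.

Thus $F(u)\in L^{q_*'}$ globally, and $U(-t)u(t)$ converges in $L^2$. Its limit is zero by Theorem 1. Strichartz's estimate from $t=\infty$ now gives
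$$\|u(t)\|_2+\mathcal N(t)\lesssim E(t)^{1-\vartheta}\mathcal N(t)^{p\vartheta}.$$

If $b\ge0$, this forces $u(t)=0$ for large $t$. If $-2<b<0$, then $(1-\vartheta)/(1-p\vartheta)=s/|b|$, and (6.1) gives
$$\|u(t)\|_2\lesssim E(t)^{s/|b|}\lesssim t^{-s/|b|}=o(t^{-s/2}).$$
In both cases, (2.2) applies on $[0,t]$ with $t_0=t$ large. It gives $\|u_0\|_2\le2\|u(t)\|_2\to0$.

**Step 4: the remaining case is impossible.** Suppose that $0<b\le2$ and $\|u(t)\|_2\to\infty$.

First let $p>2$. Then $d(p-2)/2=1-\sigma<1$, so Hölder's inequality gives $\|u(t)\|_2^p\lesssim\int\langle x\rangle|u(t)|^p$. By Step 1 and (6.1), the right side is integrable in time. This is a contradiction.

Now let $p\le2$. For large $t$, put $m=\|u(t)\|_2$, $\tau=(c_*/m)^{2/s}\le1$ and $J=[t,t+\tau]$. By the local theory, on $J\times\mathbb R^d$ we have $\|u\|_{L^2}\gtrsim m\tau^{1/2}$ and $\|u\|_{L^{q_*}}\lesssim m$. Interpolating $L^2$ between $L^p$ and $L^{q_*}$ gives
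$$\int_J\!\int|u|^p\gtrsim m^p\tau^{(d+2)/2-dp/4}\asymp\tau^{b/2}\ge|J| .$$
Consecutive intervals of this type cover a half-line, because $\|u(t)\|_2$ is locally bounded. Summing over them contradicts Step 1. ∎

## 7. The lower bounds in Theorem 2(b)

This section uses only (A1), and it is valid in every dimension. We refine the $L^{p+1}$ argument of [18, 14], working in the Banach space $X=L^{p+1,\infty}(\mathbb R^d)$; compare [3]. Real interpolation [1] gives
$$\|U(t)g\|_X\lesssim|t|^{-\delta}\|g\|_{L^{(p+1)/p,\infty}}.\tag{7.1}$$
Here $\alpha>0$, and
$$\kappa:=\delta-\alpha=1-p\delta=\frac{\gamma}{2(p+1)}\ge0 .$$

Let $v=\varepsilon U(t)f$ and $w=u-v$. Put $J_0=[0,1]$ and $J_j=[2^{j-1},2^j]$ for $j\ge1$. For $T<T_\varepsilon$, define
$$W(T)=\sup_j2^{j\alpha/2}\|w\|_{L^q(J_j\cap[0,T];X)} .$$
This is continuous in $T$, and $W(0)=0$.

On $[0,T]$, split $F(u)=F_1+F_2$ with $F_1=F(u)\mathbf 1_{\{|w|\le|v|\}}$, and extend both pieces by zero. Then $|F_1|\lesssim|v|^p$ and $|F_2|\lesssim|w|^p$. Let $w_1,w_2$ be the corresponding Duhamel terms.

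**The term $w_1$.** We claim that
$$\|w_1\|_{L^q(J_j;X)}\lesssim\varepsilon^p2^{-j\alpha/2}.\tag{7.2}$$
For $j\le3$, this follows from (2.1) and Strichartz's estimate. Let $j\ge4$.

Since $f\in L^1\cap L^2$ and $p\delta_{pr'}=1+\alpha-\delta_r$, the dispersive estimate gives
$$\|F_1\|_{L^1(J_k;L^{r'})}\lesssim\varepsilon^p2^{k(\delta_r-\alpha)}\tag{7.3}$$
for $k\ge1$, when $r=2$ or $r$ is near $p+1$. For $r$ near $p+1$, this also holds for $k=0$, by Strichartz's estimate for $v$.

By (7.3) with $r=2$ and Strichartz's estimate, the intervals $J_k$ with $k>j/2$ contribute $O(\varepsilon^p2^{-j\alpha/2})$ to (7.2).

For $k\le j/2$ and $t\in J_j$, the contribution $h_k(t)$ of $J_k$ satisfies
$$\|h_k(t)\|_r\lesssim\varepsilon^p2^{-k\alpha}2^{(k-j)\delta_r}\qquad(r\text{ near }p+1).$$
We deduce that
$$\Big\|\sum_{k\le j/2}h_k(t)\Big\|_X\lesssim\varepsilon^p2^{-j(\delta+\alpha)/2}.\tag{7.4}$$

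If $\kappa>0$, take $r=p+1$ and sum the geometric series.

If $\kappa=0$, choose $r_\pm$ with $\delta_{r_\pm}=\delta\pm\eta$, where $\eta>0$ is small. For any integer $n$, the terms with $k\le j+n$ have total $L^{r_+}$ norm $O(\varepsilon^p2^{-j\delta}2^{n\eta})$. The others have total $L^{r_-}$ norm $O(\varepsilon^p2^{-j\delta}2^{-n\eta})$. Since $X=(L^{r_-},L^{r_+})_{1/2,\infty}$, this gives (7.4), with no logarithmic loss.

Taking the $L^q(J_j)$ norm of (7.4) costs a factor $2^{j\delta/2}$. This proves (7.2).

**The term $w_2$.** By (7.1), for $t\le T$,
$$\|w_2(t)\|_X\lesssim\int_0^t(t-t')^{-\delta}\|w(t')\|_X^p\,dt' .$$
The $L^{q/p}(J_k\cap[0,T])$ norm of $\|w\|_X^p$ is at most $W^p2^{-kp\alpha/2}$. Hence the contribution of $J_k$ to $\|w_2\|_{L^q(J_j\cap[0,T];X)}$ is at most
$$CW^p2^{-j\delta/2}2^{k(1-p(\delta+\alpha)/2)}=CW^p2^{-j\delta/2}2^{k(1+p/2)\kappa}.$$
For $k\le j-2$ this is Hölder's inequality. For $k=j-1,j$ it is Young's inequality, with the kernel in $L^\rho(0,2^j)$, where $1/\rho=1-(p-1)\delta/2>\delta$.

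Sum over $k\le j$, multiply by $2^{j\alpha/2}$, and use $(p+1)\kappa/2=\gamma/4$. Together with (7.2), this gives
$$W(T)\le C\varepsilon^p+C\,\mathcal L(T)W(T)^p,\qquad \mathcal L(T)=\begin{cases}(2+T)^{\gamma/4},&p<p_{\rm st},\\ \log(2+T),&p=p_{\rm st}.\end{cases}$$
By continuity, $W(T)\le2C\varepsilon^p$ as long as $\varepsilon^{p(p-1)}\mathcal L(T)\le c$, for a small constant $c$.

**Continuation.** Suppose that $T_\varepsilon<\infty$ and $\varepsilon^{p(p-1)}\mathcal L(T_\varepsilon)\le c$. Then $u\in L^q(0,T_\varepsilon;X)$. So, on $(0,T_\varepsilon)$,
$$F(u)\in L^{q/p}_tL^{(p+1)/p,\infty}_x\subset L_t^{q/p}L_x^{r_+'}+L_t^{q/p}L_x^{r_-'},$$
where $r_-<p+1<r_+$ are close to $p+1$. Since $q/p>q'$ and the interval is finite, both spaces embed in dual Strichartz spaces. Thus $\|u(t)\|_2$ stays bounded, which contradicts maximality.

Hence $\mathcal L(T_\varepsilon)>c\,\varepsilon^{-p(p-1)}$. This gives both lower bounds. ∎

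## 8. Proof of Proposition 4

We solve a final-state problem (compare [8] for quadratic equations in dimension three), and then estimate the tail of the initial datum.

Let $v=\varepsilon G(1+it,x)$ and $S(J)=L^\infty(J;L^2)\cap L^q(J;L^{p+1})$. Consider the set of $w$ satisfying
$$\|w\|_{S(J_j)}+\|\nabla w\|_{S(J_j)}\le\varepsilon2^{-j\alpha}\qquad(j\ge0).$$
As in [15], it is complete in the weaker metric $\sup_j2^{j\alpha}\|w-\tilde w\|_{S(J_j)}$. On this set, define
$$\mathcal Tw(t)=i\int_t^\infty U(t-t')|v+w|^p(t')\,dt' .$$

The nonlinearity and its gradient are bounded by $C(|v|+|\nabla v|)^p+C(|w|+|\nabla w|)^p$. On $J_j$, the first term is $O(\varepsilon^p2^{-j\alpha})$ in $L^1L^2$. By (2.1), the second is $O(e_j\,\varepsilon2^{-j\alpha})$ in $L^{q'}L^{(p+1)/p}$, where
$$e_j=\varepsilon^{p-1}2^{-j(p-1)(\alpha-s/2)},\qquad\sum_je_j\lesssim\varepsilon^{p-1}.$$
Differences are estimated in the same way, using $\||v|^{p-1}\|_{L^1_tL^\infty_x}\lesssim\varepsilon^{p-1}$. So for small $\varepsilon$, $\mathcal T$ maps the set into itself and is a contraction. Its fixed point gives a global solution $u=v+w$ that scatters to $\varepsilon G(1)\ne0$.

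For $R\ge1$, let $\chi_R=\chi(\cdot/R)$, where $0\le\chi\le1$ is smooth, vanishes on $B(0,1/2)$, and equals $1$ outside $B(0,1)$. Then
$$(i\partial_t+\tfrac12\Delta)(\chi_Rw)=\chi_R|u|^p+\nabla\chi_R\cdot\nabla w+\tfrac12(\Delta\chi_R)w .$$
Apply Strichartz's estimate backward from time $R$, together with (2.1):
$$\|\chi_Rw\|_{S([0,R])}\lesssim\|w(R)\|_2+\frac1R\int_0^R\Big(\|w\|_{H^1}+\big\||x||v|^p\big\|_2\Big)dt+\Big(\sum_je_j\Big)\|\chi_Rw\|_{S([0,R])}.$$
The integrand is $O(\langle t\rangle^{-\alpha})$, and $\alpha<1$. Absorbing the last term gives $\|u_0\|_{L^2(|x|>R)}\lesssim R^{-\alpha}$. Dyadic summation yields $D_{u_0}(R)=O(R^\sigma)$ and $u_0\in\mathcal FH^\beta$ for every $\beta<\alpha$. ∎

This contrasts with the nonlinearities $u^2$ and $\bar u^2$ in dimension three, for which small, smooth, rapidly decaying data give global decaying solutions [9]. For $|u|^2$, the scattering solutions just constructed have non-integrable data, by Theorem 3.
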